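\documentclass[12pt, reqno, oneside]{amsart}
\usepackage{amsmath, amsthm, amssymb, geometry, hyperref}
\usepackage[parfill]{parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\Or}{\mathcal{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Pseudo-Anosov flows and torsion growth]{Pseudo-Anosov flows and exponential growth of torsion and Floer homology in towers of covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite volume hyperbolic 3-manifold has a cofinal tower of regular finite covers along which the torsion in first homology grows exponentially in the degree. More generally, an irreducible 3-manifold with empty or toroidal boundary and infinite fundamental group has such a tower if and only if it has a hyperbolic piece. For closed hyperbolic manifolds, Heegaard Floer homology also grows exponentially along the tower. The proof is dynamical. After passing to a finite cover, we realize the zeta function of a horseshoe as an extremal part of the zeta function of a pseudo-Anosov suspension flow. We then choose further covers in which the multi-orbits of the horseshoe do not cancel too much.
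\end{abstract}

\maketitle

\section{Introduction}

The closed orbits of a pseudo-Anosov flow can be assembled into a zeta function, and this function carries topological information. For the suspension flow of a fibered 3-manifold, a signed version of it is the Alexander polynomial \cite{Mil68, Fri83}. Alfieri and Tsang \cite{AT25} showed that the zeta function of a blown-up pseudo-Anosov flow is categorified by sutured Floer homology, through a chain complex generated by closed multi-orbits.

It is natural to ask how large these invariants are, and whether their size reflects hyperbolic geometry. In a finite cover of degree $d$ the chain complex of \cite{AT25} has at most $C^d$ generators. Lower bounds are harder to come by, since multi-orbits can cancel. In this paper we obtain exponential lower bounds. The main application is to a classical invariant: the order $\tors(Y)$ of the torsion subgroup of $H_1(Y;\Z)$.

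\subsection{Torsion growth}

Let $Y$ be a compact, connected, oriented, irreducible 3-manifold with empty or toroidal boundary and infinite fundamental group. Write $\vol(Y)$ for the total volume of the hyperbolic pieces in its JSJ decomposition. A \emph{cofinal regular tower} is a sequence of finite covers $Y_i \to Y$ given by nested normal subgroups of $\pi_1(Y)$ with trivial intersection. L\^e \cite{Le18} proved that every such tower satisfies
\begin{equation} \label{eq:le}
\limsup_{i \to \infty} \frac{\log \tors(Y_i)}{[Y_i:Y]} \leq \frac{\vol(Y)}{6\pi}.
\end{equation}
Conjectures of Bergeron--Venkatesh \cite{BV13}, L\^e \cite{Le18} and L\"uck \cite{Luc13} predict equality for suitable towers. See also \cite[Section 7.5]{AFW15}. To our knowledge, the left hand side of \eqref{eq:le} has not previously been shown to be positive for any cofinal regular tower.

Several weaker statements are known. Sun \cite{Sun15} showed that closed hyperbolic 3-manifolds have finite covers with arbitrary prescribed torsion summands. Liu \cite{Liu19} found nested sublattices with trivial intersection and exponential torsion growth, but these are not normal in general. Liu \cite{Liu20} and, for surfaces with boundary, Hadari \cite{Had20} showed that a pseudo-Anosov map has a lift with a homological eigenvalue off the unit circle. This gives exponential growth in the cyclic covers of one finite cover, and such covers are far from cofinal.

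\subsection{Summary of the paper}

Our main result is the following.

\begin{thm} \label{thm:main}
Suppose that $\vol(Y)>0$. There is a constant $c>0$ such that every finite cover of $Y$ is covered by a finite regular cover $Y' \to Y$ with
\[ \log \tors(Y') \geq c\, [Y':Y]. \]
In particular, this inequality holds for all terms of some cofinal regular tower.
\end{thm}

Together with \eqref{eq:le}, this determines the manifolds for which exponential growth occurs.

\begin{cor}
The manifold $Y$ has a cofinal regular tower with exponential torsion growth if and only if it has a hyperbolic piece.
\end{cor}

Our constant $c$ depends on $Y$. We do not obtain the conjectured value $\vol(Y)/6\pi$, and we say nothing about towers given in advance, such as congruence towers.

The dynamical input is that an arbitrarily large horseshoe can be isolated on the boundary of a fibered cone.

\begin{thm} \label{thm:horseshoe}
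Let $M_0$ be a compact oriented fibered 3-manifold whose monodromy is in Nielsen--Thurston normal form and has a pseudo-Anosov component. Let $\phi$ be the suspension flow, and let $k \geq 2$. There are a finite cover $M_1 \to M_0$, a free subgroup $K=\langle a_1,\dots,a_k \rangle$ of $\pi_1(M_1)$, and a class $\xi \in H^1(M_1;\Z)$ such that:
\begin{enumerate}
\item $\xi(\gamma) \geq 0$ for every closed orbit $\gamma$ of the lift of $\phi$ to $M_1$.
\item The closed orbits with $\xi(\gamma)=0$ are in bijection with the nonempty cyclic positive words in $a_1,\dots,a_k$, each orbit being freely homotopic to its word. These orbits are nonsingular and hyperbolic, with positive eigenvalues.
\end{enumerate}
\end{thm}

Thus the terms of lowest $\xi$-degree in the zeta function of $\phi$ form the zeta function of a graph, in $M_1$ and in all of its finite covers. The idea of looking for noncyclotomic behavior on a face of the Newton polytope comes from \cite{Had20, Liu20}. See also \cite{LMT23} for the dynamics associated to such faces. The additional point here is that the face is governed by a malnormal free group, whose covers we can prescribe.

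The same construction gives lower bounds for Floer homology, which we take with $\Z/2$ coefficients.

\begin{thm} \label{thm:floer}
Let $Y$ be a closed oriented hyperbolic 3-manifold. The tower $(Y_i)$ and the constant $c$ in Theorem \ref{thm:main} can be chosen so that each $Y_i$ covers a fixed pseudo-Anosov mapping torus, and
\[ \sum_{\mathfrak{s} \text{ non-torsion}} \dim HF^+(Y_i,\mathfrak{s}) \geq e^{c[Y_i:Y]}, \qquad e^{c[Y_i:Y]} \leq \dim SFH(Y_i^\sharp) \leq e^{C[Y_i:Y]} \]
for some $C$. Here $Y_i^\sharp$ is the sutured manifold of \cite{AT25}, obtained by blowing up the singular orbits of the suspension flow.
\end{thm}

It also strengthens the theorem of Hadari and Liu from one eigenvalue to a positive proportion of eigenvalues, along a cofinal tower.

\begin{thm} \label{thm:eigen}
Let $f$ be an orientation preserving pseudo-Anosov map of a compact oriented surface $S$. There are $\delta>0$, a cofinal regular tower $(S_i)$ of $S$, and lifts $f_i:S_i \to S_i$ of powers $f^{n_i}$, $n_i \geq 1$, such that at least $\delta\, b_1(S_i)$ eigenvalues of $f_i$ on $H_1(S_i;\mathbb{C})$, counted with multiplicity, have modulus at least $e^{\delta n_i}$.
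\end{thm}

\subsection{Outline of the paper}

Section \ref{sec:prelim} collects the results that we quote. In Section \ref{sec:horseshoe} we prove Theorem \ref{thm:horseshoe}, by subtracting from the fibered class a sparse collection of quasi-Fuchsian surfaces. In Section \ref{sec:graphs} we bound from below the Mahler measure of the zeta function of a graph. In Section \ref{sec:abelian} we convert Mahler measure into torsion. The tower is built in Section \ref{sec:tower}.

{\bf Notational conventions.}
\begin{itemize}
\item Closed orbits are positively oriented and need not be primitive. We use the same symbol for a flow or a cohomology class and for its pullback to a cover.
\item A \emph{loop} in a directed graph is a cyclic sequence of consecutive directed edges. An \emph{embedded multi-loop} is a possibly empty set of loops which together visit each vertex at most once.
\item A subgroup $K<V$ is \emph{malnormal} if $K \cap gKg^{-1}=1$ for all $g \in V \setminus K$.
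\end{itemize}

\section{3-manifold groups and zeta functions} \label{sec:prelim}

\subsection{Finite covers}

Suppose that $\vol(Y)>0$. Let $\Gamma=\pi_1(Y)$, and let $V<\Gamma$ be the fundamental group of a hyperbolic piece. We regard $V$ as a torsion-free lattice acting on $\Hy$ and on $S^2=\partial \Hy$. If $Y$ is hyperbolic then $V=\Gamma$.

\begin{thm} \label{thm:facts}
The following statements hold.
\begin{enumerate}
\item $Y$ has a finite cover which fibers over the circle \cite{Ago13, Wis21, PW18}.
\item $V$ is virtually compact special, and its finitely generated subgroups are separable in $V$ \cite{Ago13, Wis21}. They are also separable in $\Gamma$, because finite index subgroups of $V$ are separable in $\Gamma$ \cite{WZ10, AFW15}.
\item Any two distinct points of $S^2$ lie on opposite sides of the limit circle of some closed quasi-Fuchsian surface subgroup of $V$ \cite{KM12, CF19}.
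\end{enumerate}
\end{thm}

We need the relative form of Wise's malnormal special quotient theorem \cite{Wis21}, due to Einstein. The injectivity statement is the Dehn filling theorem \cite{Osi07}.

\begin{thm}[\cite{Ein19}] \label{thm:msqt}
Let $G$ be a virtually compact special group which is hyperbolic relative to $G_1,\dots,G_s$. There are finite index subgroups $\dot G_j<G_j$ with the following property. If $N_j \triangleleft G_j$ has finite index and $N_j<\dot G_j$ for each $j$, then $G/\langle\!\langle N_1,\dots,N_s \rangle\!\rangle$ is virtually special, hence residually finite, and each $G_j/N_j$ injects into it.
\end{thm}

\begin{prop} \label{prop:prescribe}
Let $K<V$ be a malnormal convex cocompact free subgroup. Every finite index subgroup of $\Gamma$ contains a finite index subgroup $N \triangleleft \Gamma$ with the following property. For every finite index $K' \triangleleft K$ with $K'<N$, there is a finite index $\Gamma' \triangleleft \Gamma$ with $\Gamma'<N$ and $\Gamma' \cap K=K'$.
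\end{prop}

\begin{proof}
Let $T_1,\dots,T_s$ represent the cusp subgroups of $V$. By \cite{Osi06}, $V$ is hyperbolic relative to $K,T_1,\dots,T_s$. Let $\dot K$ and $\dot T_j$ be given by Theorem \ref{thm:msqt}. Using separability, choose $N$ inside the given subgroup with $N \cap K<\dot K$ and $N \cap T_j<\dot T_j$.

Apply Theorem \ref{thm:msqt} to $K'$ and the groups $N \cap T_j$, and pass to a finite quotient into which $K/K'$ injects. Intersecting the kernel with $N$ gives a finite index subgroup $V' \triangleleft V$ with $V' \cap K=K'$ and $V' \cap T_j=N \cap T_j$.

In the JSJ graph of groups of $\Gamma$, replace $V$ by $V/V'$, and replace every other vertex or edge group $U$ by $U/(N \cap U)$. The result is a graph of finite groups. Its fundamental group is a virtually free quotient of $\Gamma$, so it has a finite quotient into which $V/V'$ injects. Take $\Gamma'$ to be the intersection of $N$ with the kernel of the map from $\Gamma$ to this finite group.
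\end{proof}

\subsection{Zeta functions}

Let $M$ be a compact oriented 3-manifold with empty or toroidal boundary and $b_1(M) \geq 2$. Let $H_M=H_1(M)/\text{Torsion}$, and let $\Delta_M \in \Z[H_M]$ be the Alexander polynomial. We use two facts.

First, let $\chi$ be a nontrivial character of $H_M$ with values in a field of characteristic zero. If $\Delta_M(\chi) \neq 0$, then the $\chi$-twisted chain complex of $M$ is acyclic, and its Reidemeister torsion is $\Delta_M(\chi)$ up to $\pm \chi(H_M)$ \cite{Tur01}.

Second, suppose that $M$ is the mapping torus of $f$, with fibered class $\eta$. The twisted Lefschetz formula \cite{Fri83} says that, after multiplying $\Delta_M$ by a unit,
\begin{equation} \label{eq:lefschetz}
\Delta_M=\exp \Big( \sum_{n \geq 1} \frac{1}{n} \sum_{F} \ind(f^n,F)\, [\gamma_F] \Big)
\end{equation}
as a power series graded by $\eta$. Here $F$ runs over the fixed point classes of $f^n$, and $\gamma_F$ is the closed orbit of period $n$ through a point of $F$. A primitive hyperbolic orbit $\gamma$ with positive eigenvalues has index $-1$ in all its iterates, so it contributes the factor $1-[\gamma]$.

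Now let $G$ be a finite directed graph, with a variable $x_e$ for each edge $e$. Let $A$ be the matrix with entries $A_{uv}=\sum_{e:u \to v} x_e$. The formula of Bowen and Lanford \cite{BL70}, reviewed in \cite[Section 6.3]{AT25}, reads
\begin{equation} \label{eq:bl}
P_G:=\det(I-A)=\prod_{\text{primitive loops } \ell} (1-[\ell]) \in \Z[H_1(G)].
\end{equation}
If $G' \to G$ is a finite abelian cover, then decomposing the regular representation of the deck group gives
\begin{equation} \label{eq:factor}
P_{G'}(\theta)=\prod_\chi P_G(\chi\theta).
\end{equation}
Here $\theta$ is a character of $H_1(G)$, and $\chi$ runs over the characters of the deck group.

\subsection{Mahler measure} \label{subsec:mahler}

Let $L$ be a finitely generated free abelian group and let $0 \neq P \in \Z[L]$. The logarithmic \emph{Mahler measure} $\m(P)$ is the average of $\log|P|$ over the torus $\Hom(L,S^1)$. It is unchanged if $L$ is enlarged. For $\eta:L \to \Z$ and $t \in S^1$, we write $t^\eta$ for the character $g \mapsto t^{\eta(g)}$.
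\begin{itemize}
\item[(M1)] The sum of the absolute values of the coefficients of $P$ is at least $e^{\m(P)}$.
\item[(M2)] If $P_0$ is the sum of the terms of $P$ of lowest $\xi$-degree, for some $\xi:L \to \Z$, then $\m(P) \geq \m(P_0)$. To see this, apply Jensen's formula to $t \mapsto P(\theta t^\xi)$ and average over $\theta$.
\item[(M3)] Suppose that $P$ has a unique term of lowest $\eta$-degree. Then the function $\theta \mapsto \int_{S^1} \log|P(\theta t^\eta)|\,dt$ is continuous, by Jensen's formula and continuity of roots. Its average is $\m(P)$.
\end{itemize}

\section{Isolating a horseshoe} \label{sec:horseshoe}

In this section we prove Theorem \ref{thm:horseshoe}. Let $\eta$ be the fibered class of $M_0$, so that $\eta(\gamma)$ is the period of a closed orbit $\gamma$. Let $X \subset M_0$ be the suspension of a pseudo-Anosov component. This is a compact $\phi$-invariant hyperbolic piece. Put $V_0=\pi_1(X)$, and identify $X$ with a compact core of $\Hy/V_0$.

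We also fix a torsion-free lattice $V<\mathrm{PSL}_2(\mathbb{C})$ containing $V_0$, and we shall arrange that \emph{$K$ is convex cocompact and malnormal in $V$}.

Choose a continuous function $h:\Hy \to \mathbb{R}$ with $h(gx)=h(x)+\eta(g)$ for $g \in V_0$, which increases at unit speed along the flow lines in the universal cover $\widetilde X \subset \Hy$. Let $\Or$ be the space of flow lines in the interior of $\widetilde X$. It is a singular flat plane. An element $g \in V_0$ multiplies horizontal and vertical lengths by $\lambda^{\eta(g)}$ and $\lambda^{-\eta(g)}$, for some $\lambda>1$. An element with $\eta(g) \neq 0$ fixes at most one point of $\Or$, and it is loxodromic if it fixes one. Such fixed points are dense.

\subsection{The horseshoe group}

Fix a rectangle $Q \subset \Or$ containing no singularity. Choose $\alpha_1,\beta_1,\dots,\alpha_k,\beta_k \in V_0$, each with positive $\eta$ and with a fixed point in the interior of $Q$, whose axes in $\Hy$ lie in distinct $V$-orbits. For a large even integer $m$, set
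\[ a_i=\alpha_i^m \beta_i^m, \qquad K=\langle a_1,\dots,a_k \rangle. \]

\begin{lemma} \label{lemma:K}
For $m$ large enough:
\begin{enumerate}
\item $K$ is free on the $a_i$, convex cocompact, and malnormal in $V$.
\item Every nonempty positive word in the $a_i$ represents a unique closed orbit in $X$. This orbit is nonsingular and has positive eigenvalues.
\item If a cyclically reduced word in the $a_i^{\pm 1}$ represents a closed orbit in $X$, then the word is positive.
\end{enumerate}
\end{lemma}

\begin{proof}
All bounds in this proof are independent of $m$. Fix a base point in $\Hy$. A reduced word in the $a_i^{\pm 1}$, spelled out in the $\alpha_i$ and $\beta_i$, determines a broken line through translates of the base point. This line consists of stretches of length comparable to $m$. Each stretch follows a translate of one of the $2k$ axes, and consecutive stretches follow different axes. Distinct $V$-translates of these axes can stay within a given distance of each other only for a bounded length. By the local-to-global principle, for large $m$ the broken lines are uniform quasigeodesics. Hence $K$ is free and convex cocompact.

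Suppose that $g \in V$ conjugates a nontrivial element of $K$ into $K$. Then $g$ carries one bi-infinite broken line to within bounded distance of another. For large $m$ these two lines follow the same sequence of axes. A letter $a_i^{\pm 1}$ of the first line follows the axes of $x\alpha_i x^{-1}$ and $x\alpha_i^m \beta_i \alpha_i^{-m}x^{-1}$, for some $x \in K$. The $2k$ axes are inequivalent under $V$, and no element of $V$ reverses an axis. So $g$ takes this pair of axes to the pair belonging to a letter of the second line with the same index and sign. Thus for some $x' \in K$ the element $x'^{-1}gx$ preserves two distinct axes, and so it is trivial. This shows that $g \in K$, and proves (1).

For large even $m$, each of $\alpha_i^m$ and $\beta_i^m$ maps a full height substrip of $Q$ onto a full width substrip of $Q$, by an affine map with positive diagonal derivative. This property is preserved by composition, and it forces a fixed point in $Q$. This proves (2).

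For (3), let $g$ be the word, $\ell$ its axis, and $\pi:\Hy \to \ell$ the nearest point projection. The axis is uniformly close to the broken line, so it stays boundedly close to $\widetilde X$. Hence $|h(x)-h(y)| \leq C_0(d(x,y)+1)$ for $x,y \in \ell$. Let $(x_j)_{j \in \Z}$ be the points at integer times on the $g$-invariant flow line. Consecutive points are a bounded distance apart. So there is $\rho$ such that $d(\pi x_j,\pi x_{j+1})<1/(2C_0)$ whenever $d(x_j,\ell)>\rho$.

Along a run of $T$ steps outside the $\rho$-neighborhood of $\ell$, the function $h$ increases by $T$, while $h \circ \pi$ changes by at most $T/2+C_0$. The difference $h-h \circ \pi$ is $g$-invariant, so the run is finite. This difference is uniformly bounded at the two ends of a maximal run, so $T$ is uniformly bounded. Thus the flow line stays uniformly close to $\ell$.

It follows that, moving forward along $\ell$, the function $h$ never drops by more than a uniform constant. But $h$ drops by at least $2m$ along a letter $a_i^{-1}$. For large $m$ there is therefore no such letter.
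\end{proof}

\subsection{Walls}

By Theorem \ref{thm:facts}(3), the fixed points of $\alpha_i$ are separated by the limit circle of a closed quasi-Fuchsian subgroup of $V_0$. Let $C_i$ be the image of this circle under $\alpha_i^{m/2}$, and let $D_i^+$ be the closed disc bounded by $C_i$ that contains the attracting point of $\alpha_i$. Let $D_i^-$ be the closure of $a_i^{-1}(S^2 \setminus D_i^+)$.

As $m \to \infty$, the disc $D_i^+$ shrinks to the attracting point of $\alpha_i$, and $D_i^-$ shrinks to the repelling point of $\beta_i$. We now fix $m$ so that Lemma \ref{lemma:K} holds and the $2k$ discs are disjoint. Then these discs exhibit $K$ as a Schottky group. In particular there are open annuli $U_i \supset C_i$, disjoint from the limit set of $K$, such that the translates $gU_i$ with $g \in K$ and $1 \leq i \leq k$ are pairwise disjoint.

Let $\Omega \subset \Hy$ be the convex hull of the limit set of $K$. Let $F_i<V_0$ be a closed surface group with limit set $C_i$ which preserves both sides of $C_i$. Let $\Pi_i \subset \Hy$ be a properly embedded plane on which $F_i$ acts cocompactly, cooriented towards $D_i^+$.

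We shall consider subgroups $V_1$ of $V_0$ containing $K$. The $V_1$-translates of $\Omega$ are called \emph{cores}, and those of the $\Pi_i$ are called \emph{walls}. The walls \emph{attached} to the core $g\Omega$ are the planes $gx\Pi_i$ with $x \in K$. This is well defined, since the stabilizer of $\Omega$ in $V$ is $K$ by malnormality.

\begin{lemma} \label{lemma:sparse}
For every $R>0$ there is a finite index subgroup $\Gamma_1<\pi_1(M_0)$ containing $K$ such that the following hold for $V_1=\Gamma_1 \cap V_0$.
\begin{enumerate}
\item Distinct cores are more than $R$ apart.
\item A wall within distance $R$ of a core is attached to it.
\item Two distinct walls within distance $R$ of each other are attached to a common core.
\end{enumerate}
Moreover, the $\Pi_i$ lie in distinct $V_1$-orbits, and their stabilizers in $V_1$ preserve coorientations.
\end{lemma}

\begin{proof}
This is an application of Klein's combination argument. As $p \to \infty$ in $F_i$, the compact sets $p(S^2 \setminus U_i)$ have diameter tending to zero and accumulate only on $C_i$. By residual finiteness, there are finite index subgroups $F_i'<F_i$ such that for all $1 \neq p \in F_i'$:
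\begin{itemize}
\item[($*$)] $p(S^2 \setminus U_i) \subset U_i$, and the convex hulls of $p(S^2 \setminus U_i)$ and $S^2 \setminus U_i$ are more than $R+2r_0$ apart.
\end{itemize}
Here $r_0$ is chosen so that each $\Pi_i$ lies within $r_0$ of the convex hull of $C_i$.

We first verify the lemma with $H=\langle K,F_1',\dots,F_k' \rangle$ in place of $V_1$. Write a core or a wall as $g_0p_1g_1 \cdots p_ng_n$ applied to $\Omega$ or to some $\Pi_j$. Here $g_s \in K$, each $p_s$ lies in some $F_i'$, and $n$ is minimal. If $n=0$, we have $\Omega$ or a wall attached to $\Omega$. If $n \geq 1$ and $p_1 \in F_i'$, then ping-pong shows that the limit set of this core or wall lies in $g_0p_1(S^2 \setminus U_i)$. By ($*$), it is then more than $R$ away from $\Omega$, and from every wall attached to $\Omega$ other than $g_0\Pi_i$. This gives (1) and (2).

For (3), translate so that the first wall is $\Pi_i$, and then translate by $F_i'$ so that $n$ is as small as possible for the second wall. If $n \geq 1$, then we cannot have both $g_0=1$ and $p_1 \in F_i'$. So the two walls are more than $R$ apart. The same ping-pong shows that the $\Pi_i$ lie in distinct $H$-orbits, with stabilizers $F_i'$.

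Let $E$ be the union of the $H$-translates of $\Omega$ and the $\Pi_i$. Since $E/H$ is compact, the elements $g \in V_0$ with $d(gE,E) \leq R$ form finitely many double cosets of $H$. By Theorem \ref{thm:facts}(2), there is a finite index subgroup $\Gamma_1 \supset H$ which misses all of them except $H$. This subgroup has the required properties.
\end{proof}

\subsection{The class $\xi$}

Give every translate of $\Pi_i$ the weight $\eta(a_i)$. For $x,y \in \Hy$, let $u_K(x,y)$ be the weighted algebraic number of $K$-translates of the $\Pi_i$ crossed by a path from $x$ to $y$. Points on a plane are counted as lying on its positive side. Since each plane separates $\Hy$, it contributes at most its weight in absolute value.

The $K$-translates of the circles $C_i$ that separate the fixed points of $a_j$ are exactly the circles $a_j^nC_j$. Hence $u_K(x,a_jx)=\eta(a_j)$. So for a fixed $x_0$, the locally bounded function
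\[ \psi(x)=h(x)-u_K(x_0,x) \]
is $K$-invariant.

\begin{proof}[Proof of Theorem \ref{thm:horseshoe}]
We choose constants in the following order. Let $w=\max_i \eta(a_i)$. Let $D$ bound the diameter of a flow segment of duration $2w$ in $\widetilde X$.

Next choose $r$ so that any set of diameter at most $D$ which meets two distinct $K$-translates of the $\Pi_i$ lies in the open $r$-neighborhood of $\Omega$. To see that $r$ exists, translate by $K$ so that one of the planes is $\Pi_i$. The other one has its limit set in $S^2 \setminus U_i$. The points within a bounded distance of the convex hulls of both $C_i$ and $S^2 \setminus U_i$ form a bounded set.

Let $B$ bound $|\psi|$ on the closed $r$-neighborhood of $\Omega$. Finally choose $R>D+2r$ so large that a flow segment of diameter at least $R/2-r$ has duration greater than $2w+4B$.

Let $M_1$ be the cover of $M_0$ given by Lemma \ref{lemma:sparse}, and let $X_1 \subset M_1$ be the piece with fundamental group $V_1$. The walls project to $k$ closed immersed cooriented surfaces in $\Hy/V_1$, which can be homotoped into the interior of $X_1$. Let $u \in H^1(M_1;\Z)$ be dual to their weighted sum, and set
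\[ \xi=\eta-u. \]
On a closed orbit outside $X_1$ we have $\xi=\eta>0$.

Define the \emph{gain} of a path in $\Hy$ to be the increase in $h$ minus the weighted algebraic number of walls crossed. Gain is additive, and for $g \in V_1$ the gain from $x$ to $gx$ is $\xi(g)$. We have two estimates.

\begin{itemize}
\item[(a)] Suppose that a flow segment of duration $T$ avoids the open $r$-neighborhoods of all cores. Cut it into at most $T/2w+1$ pieces of duration at most $2w$. By Lemma \ref{lemma:sparse}(3) and the choice of $r$, each piece meets at most one wall. So the gain is at least $T-w(T/2w+1)=T/2-w$.
\item[(b)] By Lemma \ref{lemma:sparse}(2), the gain of a path in the $R/2$-neighborhood of $\Omega$ is the increase in $\psi$. In particular $\xi$ vanishes on $K$. If both endpoints are within $r$ of $\Omega$, the gain is at least $-2B$. The same bound holds for every core.
\end{itemize}

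Let $\gamma$ be a closed orbit in $X_1$, and lift it to a flow line $\widetilde\gamma$. There are three cases.

If $\widetilde\gamma$ avoids the open $r$-neighborhoods of all cores, then applying (a) to many periods gives $\xi(\gamma) \geq \eta(\gamma)/2>0$.

If $\widetilde\gamma$ stays within $R/2$ of one core, then the deck transformation of $\gamma$ preserves that core, by Lemma \ref{lemma:sparse}(1). So $\gamma$ is conjugate in $V_1$ into $K$, and $\xi(\gamma)=0$.

Otherwise, define a \emph{visit} to be a maximal segment of $\widetilde\gamma$ that stays within $R/2$ of a core and has its endpoints within $r$ of that core. A period of $\widetilde\gamma$ consists of finitely many visits, alternating with the same number of other segments. Each of the latter avoids the open $r$-neighborhoods and has duration greater than $2w+4B$. By (a) it has gain greater than $2B$, while by (b) each visit has gain at least $-2B$. So $\xi(\gamma)>0$.

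This proves (1), and shows that $\xi(\gamma)=0$ exactly when $\gamma$ lies in $X_1$ and is conjugate in $V_1$ into $K$. By Lemma \ref{lemma:K}(2) and (3), these are the orbits represented by positive words, and each such word represents one orbit. By malnormality, two positive words are conjugate in $V_1$ only if they are cyclic permutations of each other. This proves (2).
\end{proof}

\section{The zeta function of a graph} \label{sec:graphs}

The polynomial $P_G$ of \eqref{eq:bl} is a signed count of the embedded multi-loops of $G$. In this section we show that, for a typical character, the count is exponentially large. The use of Gaussian variables is taken from Barvinok's estimator for the permanent \cite{Bar99}.

\begin{prop} \label{prop:graph}
Let $G$ be a directed graph with $n$ vertices, in which each vertex has $63$ incoming and $63$ outgoing edges. Then $\m(P_G)>n/2$.
\end{prop}

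\begin{proof}
Introduce a variable $y_v$ for each vertex, and set $P=\det(\mathrm{diag}(y_v)-A)$. Dividing row $v$ by $y_v$ shows that $\m(P)=\m(P_G)$. The variables are partitioned by rows into $n$ groups of $64$, and $P$ is homogeneous of degree one in each group.

The monomials of $P$ correspond to the embedded multi-loops of $G$, and each has coefficient $\pm 1$. Their number is the permanent of a matrix with nonnegative entries and all row and column sums equal to $64$. Write $\|P\|$ for the Euclidean norm of the vector of coefficients. The van der Waerden bound \cite{Ego81, Fal81} gives
\[ \|P\|^2 \geq 64^n\, n!/n^n \geq (64/e)^n. \]

Let $g_j$ be independent standard complex Gaussians, so that $\Ex \log|g_j|^2=-\gamma_0$, where $\gamma_0$ is Euler's constant. For vectors $v_j$ in a Hermitian space, not all zero, we claim that
\begin{equation} \label{eq:gauss}
\Ex \log \Big\| \sum_j g_jv_j \Big\|^2 \geq \log \sum_j \|v_j\|^2-\gamma_0.
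\end{equation}
Indeed, after a unitary change of the $g_j$ the squared norm is $\sum \mu_j|g_j|^2$, with $\mu_j \geq 0$ and $\sum \mu_j=\sum \|v_j\|^2$. The claim then follows from the concavity of the logarithm.

Substitute independent Gaussians for the variables of $P$, one row at a time. At each step, apply \eqref{eq:gauss} in the space of polynomials in the remaining variables. This gives
\[ \Ex \log|P(g)|^2 \geq \log\|P\|^2-n\gamma_0. \]

It remains to remove the moduli of the Gaussians. The average of $\log|P|$ over the torus with radii $(r_j)$ is nondecreasing in each $r_j$, by subharmonicity. By homogeneity it is therefore at most $\m(P)+\sum_{\text{rows}} \log \max_j r_j$, where each maximum is taken over one row. The $|g_j|^2$ are exponential variables of mean one, so the expected maximum of $64$ of them is $1+\frac12+\dots+\frac1{64}<4.75$. Using concavity again,
\[ \Ex \log|P(g)|^2 \leq 2\m(P)+n\log 4.75. \]
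Hence $2\m(P) \geq n(\log 64-1-\gamma_0-\log 4.75)>n$.
\end{proof}

\section{Torsion in abelian covers} \label{sec:abelian}

Mahler measure governs torsion growth in abelian covers \cite{SW02, Le14}. To keep our covers regular we must use the sublattices $qL \subset L$. For these, convergence to the Mahler measure is due to Dimitrov \cite{Dim16}. We need only a lower bound for prime $q$, and we include a proof.

\begin{prop} \label{prop:abelian}
Let $M$ be a compact oriented 3-manifold with empty or toroidal boundary, and let $\pi_1(M) \to L \cong \Z^b$ be a surjection with $b \geq 2$. Suppose that the image $\Delta \in \Z[L]$ of $\Delta_M$ is nonzero. Let $M(q)$ be the cover with deck group $L/qL$. Then, as $q \to \infty$ through the primes,
\[ \liminf\, q^{-b}\log \tors(M(q)) \geq \m(\Delta). \]
\end{prop}

Let $\mu_q^b$ be the set of characters of $L/qL$. It is a grid of spacing $1/q$ in the torus $\Hom(L,S^1) \cong \mathbb{R}^b/\Z^b$. We call the Galois orbit of a nontrivial character a \emph{line}. There are $(q^b-1)/(q-1)$ lines, each with $q-1$ elements.

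We use two facts from semialgebraic geometry \cite{YC04}. If $Z$ is a fixed semialgebraic subset of the torus of dimension at most $d$, then its intersection with any ball of radius $\epsilon$ is covered by $O((\epsilon/\rho)^d)$ balls of radius $\rho \leq \epsilon$. And by the {\L}ojasiewicz inequality, the modulus of a nonzero Laurent polynomial is bounded below by a constant times a power of the distance to its zero set in the torus. This zero set has dimension at most $b-1$.

\begin{lemma} \label{lemma:lines}
There is $C$ such that the proportion of lines containing a character with $|\Delta(\chi)|<q^{-C}$ tends to zero.
\end{lemma}

\begin{proof}
It suffices to treat each irreducible factor $P$ of $\Delta$.

Suppose first that $P$ is a monomial times $f(x^a)$, where $f$ is a polynomial in one variable and $0 \neq a \in L$. For large $q$, no primitive $q$-th root of unity $\omega$ is a root of $f$. By Baker's theorem on linear forms in logarithms \cite{Bak75}, $|f(\omega)| \geq q^{-C}$. The remaining lines, on which $\chi(a)=1$, have proportion $O(1/q)$.

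Otherwise the Newton polytope of $P$ has dimension at least two. Let $Z$ be the zero set of $P$ in the torus. Choose $C \geq 2$ so that for large $q$, the inequality $|P(\chi)|<q^{-C}$ forces $\chi$ to be within $1/q$ of $Z$. Call such $\chi \in \mu_q^b$ \emph{small}. We show that there are $o(q^{b-1})$ small characters, which is enough.

Let $\Lambda \subset \Z^b$ be the set of vectors orthogonal to all differences of exponents of $P$. It has rank at most $b-2$. For $v \in \Z^b \setminus \Lambda$, the derivative $\partial_vP$ in the angle coordinates is not a constant multiple of $P$. Its exponents are among those of $P$, so it is coprime to $P$. Hence the set $Z_v=Z \cap \{\partial_vP=0\}$ has dimension at most $b-2$.

Fix $\rho \geq 1$ and $\epsilon>0$, and let $Z'$ be the union of the $Z_v$ with $v \notin \Lambda$ and $|v| \leq \rho$. The $\epsilon$-neighborhood of $Z'$ is covered by $O_\rho(\epsilon^{2-b})$ balls of radius $\epsilon$. For large $q$, each of them contains $O((\epsilon q)^{b-1})$ small characters. This accounts for $O_\rho(\epsilon)\,q^{b-1}$ small characters.

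If two small characters differ by $v/q$ with $v \notin \Lambda$ and $|v| \leq \rho$, then Taylor's formula gives $|\partial_vP|=O_\rho(1/q)$ at both. So for large $q$ both are within $\epsilon$ of $Z'$. Therefore a ball of diameter $\rho/q$ contains only $O(\rho^{b-2})$ of the remaining small characters. Since $O((q/\rho)^{b-1})$ such balls cover the $1/q$-neighborhood of $Z$, there are $O(1/\rho)\,q^{b-1}$ remaining small characters. Taking $\rho$ large and then $\epsilon$ small finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:abelian}]
Let $\omega$ be a primitive $q$-th root of unity. The group ring $\Z[1/q][L/qL]$ is the product of $\Z[1/q]$ and one copy of the Dedekind ring $\Z[1/q,\omega]$ for each line. So $H_1(M(q);\Z[1/q])$ has a direct summand $H_1(M;\Z[1/q,\omega]_\chi)$ for each line.

Suppose that $\Delta(\chi) \neq 0$. Then the twisted homology groups $H_j$ are finite and $H_3=0$. The ratio $|H_1|/(|H_0||H_2|)$ is the prime-to-$q$ part of the absolute norm of the Reidemeister torsion $\Delta(\chi)$. Hence $|H_1|$ is at least the prime-to-$q$ part of the product of $|\Delta|$ over the line.

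Let $\Delta_d$ be the lowest nonzero homogeneous part of the Taylor expansion of $\Delta$ at the trivial character, where $d$ is its degree. For $\chi=(\omega^{s_1},\dots,\omega^{s_b})$ we have
\[ \Delta(\chi) \equiv \Delta_d(s_1,\dots,s_b)\,(\omega-1)^d \pmod{(\omega-1)^{d+1}}. \]
So, apart from a proportion $O(1/q)$ of the lines, the $q$-part of the norm is $q^d$. Call a line \emph{good} if this holds and if $|\Delta| \geq q^{-C}$ on it. By Lemma \ref{lemma:lines}, the proportion of good lines tends to one. Since $|\Delta|$ is bounded above,
\[ \log\tors(M(q)) \geq \sum_{\chi \text{ good}} \log|\Delta(\chi)|-O(q^{b-1}\log q) \geq \sum_{\chi \in \mu_q^b} \log\max(|\Delta(\chi)|,q^{-C})-o(q^b). \]

By the two facts quoted above, there is $\kappa>0$ such that the proportion of $\chi \in \mu_q^b$ with $|\Delta(\chi)| \leq s$ is $O(s^\kappa+1/q)$. So replacing $q^{-C}$ by a fixed $\epsilon>0$ in the last sum changes it by
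\[ q^b \int_{q^{-C}}^{\epsilon} O(s^\kappa+1/q)\,\frac{ds}{s}=q^b\,(O(\epsilon^\kappa)+o(1)). \]
After this replacement and division by $q^b$, we have a Riemann sum for the continuous function $\log\max(|\Delta|,\epsilon)$, whose average is at least $\m(\Delta)$. Now let $\epsilon \to 0$.
\end{proof}

\section{Construction of the tower} \label{sec:tower}

\subsection{Covers with large Mahler measure}

Suppose that $\vol(Y)>0$, and let $\Gamma$ and $V$ be as in Section \ref{sec:prelim}. Choose a fibered finite cover $M_0 \to Y$, taking $M_0=Y$ if $Y$ is given as a mapping torus. Put its monodromy in normal form. A piece $X \subset M_0$ covering the hyperbolic piece with group $V$ is the suspension of a pseudo-Anosov component. Apply Section \ref{sec:horseshoe} with $k=63$. We obtain $\Gamma_1=\pi_1(M_1)$, classes $\eta$ and $\xi$, and a subgroup $K$ which is convex cocompact and malnormal in $V$.

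Let $\Gamma_2$ be the normal core of $\Gamma_1$ in $\Gamma$. The finitely many $\Gamma$-conjugates of $\eta$ and $\xi$ define a homomorphism from $\Gamma_2$ onto a free abelian group $L_2$. Its kernel is normal in $\Gamma$, so $\Gamma$ acts on $L_2$. The rank $b$ of $L_2$ is at least two. Indeed, $\eta$ is positive on all closed orbits, while $\xi$ vanishes on some and is positive on those covering the orbit of $\alpha_1$.

Let $\Gamma'<\Gamma_2$ have finite index, and let $Y'$ be the corresponding cover. Let $G(\Gamma')$ be the directed graph with vertex set $\Gamma' \backslash \Gamma_1$ and edges $\Gamma'x \to \Gamma'xa_i$. By Theorem \ref{thm:horseshoe}(2), the loops of $G(\Gamma')$ correspond to the closed orbits in $Y'$ with $\xi=0$. A loop which starts at $\Gamma'x$ and reads the word $g$ has the class of $xgx^{-1} \in \Gamma'$. Let
\[ Z_{\Gamma'} \in \Z[L_2] \]
be the image of $P_{G(\Gamma')}$ under this assignment. Its unique term of lowest $\eta$-degree is $1$.

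By Theorem \ref{thm:horseshoe}(1), every term in the exponent of \eqref{eq:lefschetz} has nonnegative $\xi$-degree. Discarding the terms of positive degree and using \eqref{eq:bl}, we see that
\begin{equation} \label{eq:face}
Z_{\Gamma'} \text{ is the part of lowest $\xi$-degree of the image of $\Delta_{Y'}$ in } \Z[L_2].
\end{equation}

\begin{prop} \label{prop:large}
Every finite index subgroup of $\Gamma_2$ contains a finite index subgroup $\Gamma' \triangleleft \Gamma$ with $\m(Z_{\Gamma'}) \geq \frac12[\Gamma_1:\Gamma']$.
\end{prop}

\begin{proof}
Choose $N$ inside the given subgroup as in Proposition \ref{prop:prescribe}. Put $K_0=K \cap N$ and $n=[K:K_0]$. Let $G$ be the directed Cayley graph of $K/K_0$ with respect to $a_1,\dots,a_{63}$, so that $\pi_1(G)=K_0$. For a character $\chi$ of $K_0$, define
\[ \Phi(\chi)=\int_{\Hom(L_2,S^1)} \log \big| P_G(\chi \cdot \theta|_{K_0}) \big| \, d\theta. \]
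Integrating first in the direction of $\eta$ and using (M3), we see that $\Phi$ is continuous. Its average is $\m(P_G)$, which is greater than $n/2$ by Proposition \ref{prop:graph}. So for some integer $\ell$, the average of $\Phi$ over the characters with $\chi^\ell=1$ is at least $n/2$.

Let $K'$ be the kernel of $K_0 \to H_1(K_0;\Z/\ell)$. It is normal in $K$. Proposition \ref{prop:prescribe} gives $\Gamma' \triangleleft \Gamma$ with $\Gamma'<N$ and $\Gamma' \cap K=K'$.

The graph $G(\Gamma')$ has $[\Gamma_1:\Gamma']/[K:K']$ components, each a copy of the Cayley graph of $K/K'$. The polynomial $Z_{\Gamma'}$ is the product of one factor for each component. These factors differ by the action of $\Gamma_1$ on $L_2$, so they have the same Mahler measure. By \eqref{eq:factor}, this measure is
\[ \sum_{\chi^\ell=1} \Phi(\chi) \geq \frac n2\,[K_0:K']=\frac12[K:K']. \]
Summing over the components proves the proposition.
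\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $c=1/(3[\Gamma:\Gamma_1])$. Given a finite index subgroup of $\Gamma$, apply Proposition \ref{prop:large} to its intersection with $\Gamma_2$. Let $\Gamma'$ be the resulting subgroup and $Y'$ the corresponding cover. Let $L<L_2$ be the image of $\Gamma'$, and let $\Delta \in \Z[L]$ be the image of $\Delta_{Y'}$. By \eqref{eq:face} and (M2), $\Delta$ is nonzero and
\[ \m(\Delta) \geq \m(Z_{\Gamma'}) \geq \tfrac12[\Gamma_1:\Gamma']=\tfrac32\,c\,[Y':Y]. \]
The kernel $\Gamma'(q)$ of $\Gamma' \to L/qL$ is normal in $\Gamma$. By Proposition \ref{prop:abelian}, for all large primes $q$,
\[ \log\tors(Y'(q)) \geq c\,q^b\,[Y':Y]=c\,[Y'(q):Y]. \]
This proves the first statement.

To obtain a tower, enumerate the finite index subgroups of $\Gamma$. At step $i$, apply the construction to the intersection of the $i$-th subgroup with the group of the previous term. The resulting tower is cofinal because $\Gamma$ is residually finite.
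\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:floer}]
Let $Y_i=Y'(q)$ be a term of the tower, and write $Z=Z_{\Gamma'(q)}$. By \eqref{eq:factor},
\[ \m(Z)=q^b\,\m(Z_{\Gamma'}) \geq c\,[Y_i:Y]. \]
By (M1), the absolute values of the coefficients of $Z$ add up to at least $e^{c[Y_i:Y]}$.

For non-torsion $\mathfrak{s}$, the Euler characteristic of $HF^+(Y_i,\mathfrak{s})$ is, up to sign, the coefficient of $\mathfrak{s}$ in the Turaev torsion \cite[Theorem 1.2]{OS04}. The Turaev torsion projects to the symmetrized Alexander polynomial. The nonzero class $\xi$ is nonnegative on closed orbits, so it lies in the closure of the fibered cone. There the Alexander norm equals the Thurston norm \cite{McM02}, and so it is positive. Hence the terms of $\Delta_{Y_i}$ of lowest $\xi$-degree come from non-torsion $\text{spin}^c$-structures. By \eqref{eq:face} they project to $Z$, which gives the first inequality.

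A suspension flow has no perfect fits. By \cite[Theorem 1.7]{AT25}, a graded Euler characteristic of $SFH(Y_i^\sharp)$ equals $\prod(1-[\gamma])$, where $\gamma$ runs over the primitive closed orbits of the blown-up flow. In $Y_i$, the boundary orbits are positive multiples of singular orbits, so they have positive $\xi$-degree. Thus the image of this polynomial in $\Z[L_2]$ also has $Z$ as its part of lowest $\xi$-degree. This gives the lower bound for $\dim SFH(Y_i^\sharp)$.

For the upper bound, the chain complex of \cite{AT25} has at most $4^s$ generators, where $s$ is the number of sectors of the veering branched surface. This number is multiplicative under finite covers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eigen}]
Let $Y=M_0$ be the mapping torus of $f$. Each term $Y_i=Y'(q)$ of the tower is the mapping torus of a lift $f_i$ of a power $f^{n_i}$ to a regular cover $S_i \to S$ of degree $d_i$, where $n_id_i=[Y_i:Y]$. The $S_i$ form a cofinal regular tower.

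Consider the Reidemeister torsion of $Y_i$ twisted by $t^\eta$. Up to units and cyclotomic factors it is $\det(I-t^{n_i}f_{i*})$, whose Mahler measure is $\sum_j \log^+|\nu_j|$. Here the $\nu_j$ are the eigenvalues of $f_i$ on $H_1(S_i;\mathbb{C})$. Up to a unit, the torsion is also $\prod_{\chi \in \mu_q^b} \Delta(\chi t^\eta)$. By (M3), the Mahler measure of this product is $q^b(\m(\Delta)+o(1))$. Taking $q$ large at each step, we get
\[ \sum_j \log^+|\nu_j| \geq c\,n_id_i. \]

There are $b_1(S_i) \leq d_i\,b_1(S)$ eigenvalues. Each has modulus at most $\lambda^{n_i}$, where $\lambda$ is the dilatation of $f$. If $\delta \leq c/(2b_1(S))$, then the eigenvalues of modulus less than $e^{\delta n_i}$ contribute at most $c\,n_id_i/2$ to the sum. So at least $c\,d_i/(2\log\lambda)$ eigenvalues have modulus at least $e^{\delta n_i}$. Decreasing $\delta$ if necessary proves the theorem.
\end{proof}

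\end{document}
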